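# Homotopy types in the covering spaces of projective varieties

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

**1. Introduction**
Three questions; the answers; plan of paper.

**2. Background**
Earlier work and sources of the construction; localization.

**3. Hyperplanes in the ball**
Placing a complex at infinity; congruence subgroups; clusters.

**4. The retraction**
First letters in a graph product; labels and monodromy; a covering of an abelian branched cover; the two maps.

**5. Projective varieties**
Roots of line bundles; the global quotient; removing the singularities.

**6. Universality results**
The main theorems; one variety for all complexes; consequences for nonabelian cohomology; problems.

## 1. Introduction

The homotopy type of a simply connected smooth complex projective variety is severely constrained by Hodge theory. It is formal [DGMS], and its rational homotopy groups carry mixed Hodge structures [Mo]. When $\pi_1(X)$ is infinite, the higher homotopy groups of $X$ are those of a noncompact manifold, the universal covering $\tilde X$, and these theorems no longer apply.

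Simpson ([Si](i), §2) showed that these groups can be very large even when $\pi_1(X)$ is free abelian. He proposed to study instead the *nonabelian cohomology* $\underline{Hom}(X_B,T)$. Here $T$ is a connected $n$-stack whose $\pi_1$ is an affine algebraic group and whose higher homotopy groups are finite dimensional vector spaces. In the form of schematic homotopy types [Toe], this idea has produced a Hodge decomposition, a formality theorem and new restrictions on homotopy types [KPT], [Pr].

Those results concern the part of the homotopy type which is seen by finite dimensional representations of $\pi_1(X)$. We return to the homotopy type itself, and ask:

(A) which homotopy types occur inside $\tilde X$, and does any form of formality or of weights survive there?

(B) how many of them can occur for one and the same $X$?

(C) can the groups $\pi_i(X)\otimes\mathbf Q$ be recovered from the nonabelian cohomology?

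Question (C) is the general form of the problem which closes §2.3 of [Si](i). By "occur" we mean "be a homotopy retract". The homotopy groups and the cohomology of a retract split off from those of the ambient space, together with their Whitehead and Massey products.

The answer to (A) is that every finite homotopy type occurs. Write $K[1/p]$ for the space obtained from $K$ by keeping the fundamental group and inverting $p$ in the higher homotopy groups.

**Theorem** (6.1.1, 6.1.2). *Let $K$ be a finite connected complex of dimension at most $d$, where $d\geq2$, and let $p$ be a prime.*

1. *$K$ is a homotopy retract of a covering space of a projective variety with finite quotient singularities.*
2. *$K[1/p]$ is a homotopy retract of $X'[1/p]$, for a covering space $X'$ of a smooth projective variety $X$ of dimension $d$.*

In particular, every simply connected finite complex is rationally a retract of the universal covering of a smooth projective variety. Neither formality nor the existence of weights imposes any condition on such retracts.

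For (B), we show that a single $X$ of dimension $d$ works for all complexes of dimension at most $d$ (6.2.2). This is the only place where we use a recent preprint, namely the higher Higman embedding theorem [BM], [OA].

The answer to (C) is negative. Any simply connected finite complex can be placed in $\tilde X$ as a rational retract, in such a way that all of its homotopy groups are killed by all nonabelian cohomology classes of $X$ (6.3.2).

We do not obtain an integral version of part (2), and we have no control over $\pi_1(X)$. Thus (A) and (C) are not answered here for abelian fundamental groups.

The plan is as follows. In §2 we discuss earlier work. In §3 we put $K$ on the boundary of a complex ball and attach a hyperplane to each edge. We then spread these hyperplanes around by a deep congruence subgroup, and show that the new hyperplanes fall into clusters which look small from the center.

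In §4 we form an abelian branched cover of the ball, in which crossing the hyperplane of an edge $uv$ leads from a sheet named $u$ to a sheet named $v$. This gives a map from $K$ into the cover. Because the clusters are small, their monodromy can be rearranged so that every sheet of a further covering has a position in $K$, and this gives the retraction. In §5 we descend to projective varieties. The results are stated and proved in §6.

## 2. Background

### 2.1 Earlier work

Universality theorems are known for singular varieties. Simpson [Si](ii) realized every finitely presented group as the fundamental group of an irreducible projective variety. Kapovich and Kollár [KK] realized every finite complex, up to homotopy, as the dual complex of a normal crossings variety. These constructions use singularities which produce cohomology of weight zero. A projective variety with quotient singularities has pure cohomology, and its rational Hodge theory is like that of a smooth variety.

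For smooth varieties, Toledo [Tol] found fundamental groups which are not residually finite. Dimca, Papadima and Suciu [DPS] found groups with exotic finiteness properties, with universal coverings which are wedges of spheres. Hu and Wu [HW] recently constructed surfaces whose universal covering is an infinite wedge of $2$-spheres and whose fundamental group has no nontrivial finite quotient. Their surfaces already have classes in $\pi_2$ which nonabelian cohomology does not see. We know of no earlier result which realizes arbitrary homotopy types in coverings of smooth projective varieties.

Several ideas used below are borrowed.

- Branched covers of ball quotients along totally geodesic divisors come from Mostow and Siu [MS] and Stover and Toledo [ST].
- Separating hyperplanes by congruence conditions is standard, see [BHW]. Proposition 3.3.2 is in the spirit of the combination theorems of Baker and Cooper [BC].
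- The retraction by first letters is a finite-order version of the observation of Bestvina and Brady [BB] that their level sets are built from copies of the defining complex.
- That quotients by groups with torsion can have arbitrary homotopy type is due to Leary and Nucinkis [LN].
- In §5 we use the covering trick of Bloch and Gieseker [BG] and Serre's approximation of classifying spaces [Se](i). The complex in 6.3.2 imitates the mitoses of [BDH].

### 2.2 Localization

For a connected CW complex $X$, let $X\to X[1/p]$ be the fiberwise localization of $X$ over $K(\pi_1(X),1)$, see [BK]. This map is an isomorphism on $\pi_1$, and identifies $\pi_i(X[1/p])$ with $\pi_i(X)\otimes\mathbf Z[1/p]$ for $i\geq2$. The construction is functorial and commutes with passage to covering spaces. For simply connected $X$ it is the usual localization.

Suppose we have maps $\rho:X\to K$ and $j:K\to X[1/p]$ such that $\rho[1/p]\circ j$ is homotopic to the localization map. Then, by localizing $j$, we see that $K[1/p]$ is a homotopy retract of $X[1/p]$.

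## 3. Hyperplanes in the ball

### 3.1 Placing the complex at infinity

**3.1.1.** Until the end of §5.2, fix a prime $p$ and a finite connected simplicial complex $K$ of dimension $d\geq1$. Embed $K$ in the unit sphere of some $\mathbf R^N$. Since $K$ is a neighborhood retract, we can fix $0<\delta<1$ and a retraction $r_0$ of the $12\delta$-neighborhood of $K$ in $\mathbf R^N$ onto $K$.

Put $\eta=\delta^2/16$. Choose $0<\mu\leq\delta$ so small that
$$(1-\eta)^2+4(d+1)^2\mu^4/\eta^2<1 .$$
Subdivide $K$ so that every simplex has diameter at most $\mu$. Let $V$ and $E$ be the sets of vertices and edges. Orient each edge $a$, with initial vertex $a^-$ and final vertex $a^+$.

Let $B$ be the open unit ball in $\mathbf C^n=\mathbf C^N\times\mathbf C^E$, with center $o$. We regard $K$ as a subset of its boundary. For $z\neq o$ write $\vec z=z/|z|$. Vertical bars denote Euclidean lengths, while $\operatorname{dist}$ denotes the complex hyperbolic distance, normalized to have curvature at most $-1$.

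On $\mathbf C^{n+1}$ consider the hermitian form
$$h(x,y)=-\sqrt2\,x_0\bar y_0+x_1\bar y_1+\dots+x_n\bar y_n .$$
The map $z\mapsto\mathbf C\cdot(2^{-1/4},z)$ identifies $B$ with the set of negative lines. Call an affine function on $\mathbf C^n$ *rational* if it is a positive multiple of $z\mapsto h((2^{-1/4},z),e)$ for some $e\in\mathbf Z[\sqrt2]^{n+1}$. These functions are dense among the affine functions with real coefficients.

**Lemma 3.1.2.** *There are rational affine functions $\ell_a$ $(a\in E)$, with linearly independent linear parts and with $\ell_a(o)>0$, having the following properties. Write $D_a=B\cap\{\ell_a=0\}$.*

1. *If $z\in D_a$ then $|\vec z-a^-|<\delta$.*
2. *For each simplex $\tau$ of $K$ there is a real point $b_\tau\in B$ at which $\ell_a$ vanishes if $a\subset\tau$, and is positive otherwise.*

*Proof:* Write $z=(x,\xi)$ and start with
$$\ell_a(x,\xi)=1-\eta-x\cdot a^-+\eta\,\xi_a .$$
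The linear parts are independent. If $|z|\leq1$ and $\ell_a(z)=0$, then $\operatorname{Re}(x\cdot a^-)\geq1-2\eta$. Hence $|\vec z-a^-|^2\leq4\eta=\delta^2/4$.

Given $\tau$, choose one of its vertices $v$ and put $x=(1-\eta-\mu^2)v$. Then $\ell_a(x,0)\geq\mu^2$ for every $a$. For $a\subset\tau$ we have $\ell_a(x,0)\leq2\mu^2$, because $1-v\cdot a^-=|v-a^-|^2/2$. Put $\xi_a=-\ell_a(x,0)/\eta$ for $a\subset\tau$, and $\xi_a=0$ otherwise. The point $b_\tau=(x,\xi)$ lies in $B$ by the choice of $\mu$, and it satisfies (2).

All of these properties survive a small real perturbation of the $\ell_a$. For (1) this follows from compactness of the closed ball. For (2) it follows from independence of the linear parts. Thus we can make the $\ell_a$ rational. ///

We call the $D_a$ the *principal hyperplanes*. Let $e_a\in\mathbf Z[\sqrt2]^{n+1}$ be corresponding vectors. They are linearly independent, and $h(e_a,e_a)>0$ since $D_a\neq\emptyset$.

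### 3.2 Congruence subgroups

Put $\mathcal O=\mathbf Z[\sqrt2,i]$. The automorphism $\sqrt2\mapsto-\sqrt2$ fixing $i$ turns $h$ into a positive definite form. Consequently $h(e,e)\neq0$ for every nonzero $e\in\mathcal O^{n+1}$. For the same reason, the Gram matrix of any subset of the $e_a$ is nondegenerate.

For an integer $q\geq3$, let $\Gamma$ be the group of $h$-unitary matrices over $\mathcal O$ which are congruent to $1$ modulo $q$. It is a torsion-free cocompact lattice in $U(n,1)$ [BHC]. It therefore acts freely on $B$, and $Y=B/\Gamma$ is a smooth projective variety.

From now on a *hyperplane* means one of the sets $\gamma D_a$ with $\gamma\in\Gamma$. We call $a$ its *color*.

**Lemma 3.2.1.** *Given $R>0$, the following hold for all sufficiently large $q$.*

1. *The color of a hyperplane is well defined, and distinct hyperplanes of the same color are at distance greater than $R$.*
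2. *A family of hyperplanes whose mutual distances are at most $R$ is carried, by an isometry of $B$, onto the family of principal hyperplanes with the same colors.*

*Proof:* Suppose $\operatorname{dist}(\gamma D_a,\gamma'D_b)\leq R$. The number
$$h(\gamma e_a,\gamma'e_b)-h(e_a,e_b)$$
belongs to $q\mathcal O$. Its absolute value is bounded independently of $q$, because pairs of complex hyperplanes at distance at most $R$ form a compact set modulo $U(n,1)$. Its image under $\sqrt2\mapsto-\sqrt2$ is bounded by the Cauchy–Schwarz inequality. These two embeddings make $\mathcal O$ a lattice in $\mathbf C^2$, so the number vanishes when $q$ is large.

If $a=b$, it follows that $\gamma e_a-\gamma'e_a$ has norm zero, and hence is zero. If $a\neq b$, the two vectors have a nondegenerate Gram matrix, so they define different hyperplanes. This proves (1).

In (2), the vectors of the family have the same nondegenerate Gram matrix as the corresponding $e_a$. Witt's theorem gives the isometry. ///

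In particular the hyperplanes are locally finite and cross normally. The image $\bar D_a$ of $D_a$ in $Y$ is a smooth divisor, and these divisors cross normally too.

### 3.3 Clusters

A *cluster* is a connected component of the union of the non-principal hyperplanes.

**Lemma 3.3.1.** *There is a constant $C$, depending only on the principal hyperplanes, with the following property. If $S$ is a connected union of principal hyperplanes, then any $x,y\in S$ are joined in $S$ by a path of length at most $\operatorname{dist}(x,y)+C$.*

*Proof:* We use a consequence of comparison with the hyperbolic plane. If the angle at $x'$ between $x$ and $y$ is at least $\alpha>0$, then
$$\operatorname{dist}(x,x')+\operatorname{dist}(x',y)\leq\operatorname{dist}(x,y)+C(\alpha).\tag{$*$}$$
Let $x\in D_a$ and $y\in D_b$. There are finitely many triples $(S,a,b)$, so we may fix one. Hyperplanes are convex, so we may assume $a\neq b$.

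Suppose $F=D_a\cap D_b$ is nonempty. Let $x'$ be the point of $F$ nearest to $x$. The segment $[x',x]$ starts in the complex line normal to $F$ in $D_a$. This line makes a positive angle with $D_b$, and the angle is independent of $x'$ by homogeneity along $F$. Since $[x',y]\subset D_b$, the path $[x,x']\cup[x',y]$ works by $(*)$.

Suppose $F$ is empty. The Gram matrix of $e_a,e_b$ is nondegenerate, so $D_a$ and $D_b$ have a common perpendicular $[x',y']$ of positive length. The angle at $x'$ between $y'$ and $y$ is at most the angle of parallelism for that length, which is less than $\pi/2$. The angle at $x'$ between $x$ and $y$ is therefore bounded below, and $(*)$ applies. Also $\operatorname{dist}(y',y)\leq\operatorname{dist}(x',y)$. Now follow $[x,x']$, then a fixed path in $S$ from $x'$ to $y'$, then $[y',y]$. ///

**Proposition 3.3.2.** *If $q$ is large enough, then $|\vec x-\vec y|<\delta$ for any two points $x,y$ of the same cluster.*

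*Proof:* Take $R$ large, and $q$ as in 3.2.1. Let $c$ be an upper bound for the distances from $o$ to the $D_a$. By 3.2.1(1), every cluster $\kappa$ is at distance at least $R-c$ from $o$.

The set $\kappa$ is closed, and any two of its points are joined by a rectifiable path in it. Hence there is a shortest path from $x$ to $y$ in $\kappa$.

Consider a subarc of length at most $R$. The non-principal hyperplanes meeting it have mutual distances at most $R$. Their union is connected, contains the subarc, and is contained in $\kappa$. By 3.2.1(2) and 3.3.1, the length of the subarc exceeds the distance between its endpoints by at most $C$.

Our path is therefore an $R$-local $(1,C)$-quasigeodesic. Once $R$ is large compared with $C$, it is a global quasigeodesic with constants depending only on $C$ ([CDP], Ch. 3, Théorème 1.4). By the stability of quasigeodesics ([BH], III.H.1.7), the segment $[x,y]$ lies within a distance $C_1$ of the path, with $C_1$ independent of $R$ and $q$.

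Thus $[x,y]$ stays at distance at least $R-c-C_1$ from $o$. The angle which it subtends at $o$ tends to zero as $R\to\infty$. This angle is the Euclidean angle between $\vec x$ and $\vec y$. ///

**3.3.3.** Choose a closed Euclidean ball $\Omega\subset B$, centered at $o$ and containing all the $b_\tau$. Fix $q$ so large that the above results hold and that only principal hyperplanes meet $\Omega$.

Let $B^\circ$ be the complement of all the hyperplanes. For any space over $B$, a superscript $\circ$ denotes the part lying over $B^\circ$. Put $\Pi=\pi_1(B^\circ,o)$.

## 4. The retraction

### 4.1 First letters

Say that $u,v\in V$ are *close* if $|u-v|\leq10\delta$. Define the graph product
$$W=\langle\, s_v\ (v\in V)\ \mid\ s_v^p=1,\quad s_us_v=s_vs_u\text{ if }u,v\text{ are close}\,\rangle .$$
Let $\deg:W\to\mathbf Z/p$ send each $s_v$ to $1$. For $V'\subset V$, let $W(V')$ be the subgroup generated by the $s_v$ with $v\in V'$. It is abelian if the elements of $V'$ are pairwise close.

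Consider words $s_{v_1}^{m_1}\cdots s_{v_k}^{m_k}$ with $m_j\not\equiv0 \pmod p$. We allow ourselves to interchange neighboring factors whose indices are close. A word is *reduced* if such interchanges never bring together two factors with the same index.

The normal form theorem [Gr] says that each element of $W$ has a reduced word, unique up to these interchanges, and that this word has the smallest possible number of factors. We call $v$ a *first letter* of $w\neq1$ if some reduced word for $w$ begins with a power of $s_v$.

**Lemma 4.1.1.** *Suppose the elements of $V'$ are pairwise close. Then all first letters of all nontrivial elements of a coset $wW(V')$ are pairwise close.*

*Proof:* Two distinct first letters of a single element are close, since the corresponding factors must at some point be interchanged.

Let $w_0$ be an element of the coset with the fewest factors. No reduced word for $w_0$ ends in a factor with index in $V'$. So for $u\in W(V')$, juxtaposing reduced words gives a reduced word for $w_0u$. A first letter of $w_0u$ is consequently either a first letter of $w_0$, or an element of $V'$ which is close to every index occurring in $w_0$. Any two vertices of these kinds are close. ///

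### 4.2 Labels and monodromy

**4.2.1.** Put $Q=(\mathbf Z/p)^V$, with basis $[v]$, and put $\partial a=[a^+]-[a^-]$ for $a\in E$.

For a cluster $\kappa$, let $V_\kappa$ be the set of endpoints of those edges $a$ for which $D_a$ meets $\kappa$. If $V_\kappa\neq\emptyset$, choose a map $r_\kappa:V\to V_\kappa$ which is the identity on $V_\kappa$. Otherwise let $r_\kappa:V\to V$ be a constant map.

Give each hyperplane $H$, of color $a$, the *label*
$$w_H=\begin{cases}s_{a^-}^{-1}\,s_{a^+}&\text{if }H=D_a,\\[2pt] s_{r_\kappa(a^-)}^{-1}\,s_{r_\kappa(a^+)}&\text{if }H\text{ is non-principal and lies in the cluster }\kappa .\end{cases}$$
All labels have degree zero.

**Lemma 4.2.2.** *Let $z\in B-\{o\}$, and let $H_1,\dots,H_k$ be the hyperplanes through $z$, with colors $a_1,\dots,a_k$.*

1. *The labels $w_{H_j}$ lie in $W(\{v:|v-\vec z|<3\delta\})$.*
2. *If $\sum m_j\,\partial a_j=0$ in $Q$, then $\prod w_{H_j}^{m_j}=1$.*

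*Proof:* By 3.1.2(1), both endpoints of $a$ are within $2\delta$ of the direction of any point of $D_a$. By 3.3.2, all elements of $V_\kappa$ are then within $3\delta$ of the direction of any point of $\kappa$. If $V_\kappa=\emptyset$, the labels in $\kappa$ are trivial. This proves (1).

The non-principal hyperplanes through $z$ all belong to one cluster $\kappa$. Put $r=r_\kappa$, or $r=\mathrm{id}$ if there are no such hyperplanes. In the first case a principal hyperplane through $z$ meets $\kappa$, so $r$ fixes the endpoints of its color. Hence
$$w_{H_j}=s_{r(a_j^-)}^{-1}\,s_{r(a_j^+)}\quad\text{for all }j .$$
The generators appearing here commute with each other. So $[v]\mapsto s_{r(v)}$ defines a homomorphism on the subgroup of $Q$ spanned by the endpoints of the $a_j$. It sends $\partial a_j$ to $w_{H_j}$, which proves (2). ///

**4.2.3.** Choose a finite set $\Theta$ of unit vectors such that the open cones
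$$C_\theta^*=\{z\in B-\{o\}:|\vec z-\theta|<\delta\},\qquad\theta\in\Theta,$$
cover $B-\{o\}$. Let $\beta$ be an open ball around $o$ which meets no hyperplane. Put
$$C_\theta=C_\theta^*\cup\beta,\qquad V_\theta=\{v\in V:|v-\theta|<4\delta\},\qquad W_\theta=W(V_\theta).$$
Add to $\Theta$ an index $0$, with $C_0^*=C_0=\beta$ and $V_0=\emptyset$. We record three facts.

(a) Every intersection of the sets $C_\theta$ is open and star-shaped about $o$. Its part over $B^\circ$ is therefore connected.

(b) If $H$ meets $C_\theta$, then $w_H\in W_\theta$, by 4.2.2(1).

(c) If $C_\theta^*$ meets $C_{\theta'}^*$, then the elements of $V_\theta\cup V_{\theta'}$ are pairwise close. In particular each $W_\theta$ is abelian.

For a loop $g$ in $B^\circ$, let $\operatorname{lk}(g,H)$ be its linking number with $H$. This vanishes if $g$ bounds a disc disjoint from $H$, so it vanishes for all but finitely many $H$. Define a homomorphism
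$$\lambda:\Pi\to Q,\qquad\lambda(g)=\sum_H\operatorname{lk}(g,H)\,\partial(\text{color of }H).$$

**Lemma 4.2.4.** *There is a homomorphism $\varphi:\Pi\to W$, with values of degree zero, such that for every $\theta$ and every loop $g$ in $C_\theta^\circ$,*
$$\varphi(g)=\prod_Hw_H^{\operatorname{lk}(g,H)}\in W_\theta .$$

*Proof:* Since $C_\theta$ is contractible, only hyperplanes meeting $C_\theta$ contribute to the product. By (b) and (c), the formula defines a homomorphism $\pi_1(C_\theta^\circ,o)\to W_\theta$. Two of these homomorphisms agree on loops in $(C_\theta\cap C_{\theta'})^\circ$, being given by the same product. By (a), van Kampen's theorem applies to the open cover $\{C_\theta^\circ\}$ of $B^\circ$ and produces $\varphi$. ///

### 4.3 A covering of the branched cover

**4.3.1.** For each $a$, choose a holomorphic function $f_a$ on $B$ which vanishes simply along the hyperplanes of color $a$ and nowhere else. Put
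$$\widehat B=\{(z,y)\in B\times\mathbf C^E:\ y_a^p=f_a(z)\text{ for all }a\}.$$
The group $(\mathbf Z/p)^E$ acts by multiplying the $y_a$ by roots of unity. Define
$$A=\ker\big(\partial:(\mathbf Z/p)^E\to Q\big),\qquad M=\widehat B/A .$$
Then $M^\circ\to B^\circ$ is the connected covering belonging to $\ker\lambda$. Let $(M')^\circ\to B^\circ$ be the connected covering belonging to $\ker\lambda\cap\ker\varphi$.

Call an open Euclidean ball $\Delta$ with center $z$ *adapted* if it is contained in some $C_\theta$ and meets only the hyperplanes through $z$. All small enough balls are adapted. The equations show that each component of $M$ over $\Delta$ has exactly one point over $z$, and that its part over $\Delta^\circ$ is connected and dense.

**Lemma 4.3.2.** *The covering $(M')^\circ\to M^\circ$ extends to an unramified covering $M'\to M$.*

*Proof:* Let $\Delta\subset C_\theta$ be adapted. The group $\pi_1(\Delta^\circ)$ is free abelian on the meridians of the hyperplanes $H_j$ through its center. Join $\Delta^\circ$ to $o$ by a path in $C_\theta^\circ$. The $j$-th meridian then has images $\partial a_j$ under $\lambda$ and $w_{H_j}$ under $\varphi$.

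By 4.2.2(2), an element of $\pi_1(\Delta^\circ)$ killed by $\lambda$ is also killed by $\varphi$. Thus $(M')^\circ\to M^\circ$ is trivial over each component of $M^\circ|_\Delta$. Extend it as a trivial covering over the corresponding component of $M|_\Delta$. These extensions agree on overlaps, since $M^\circ$ is dense and does not locally disconnect $M$. ///

The description of the components over an adapted ball now holds for $M'$ as well.

### 4.4 The two maps

Fix a vertex $v_0$. A point of $(M')^\circ$ over $z$ is represented by a path $\alpha$ in $B^\circ$ from $o$ to $z$. Two paths give the same point when the loop which they form is killed by both $\lambda$ and $\varphi$.

**4.4.1. The map to $K$.** Suppose $z\in C_\theta^\circ$. Choose a path $\alpha'$ from $o$ to $z$ in $C_\theta^\circ$, and put
$$c_\theta(\alpha)=s_{v_0}\,\varphi(\alpha\alpha'^{-1})\,W_\theta\ \in\ W/W_\theta .$$
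By 4.2.4 this coset does not depend on $\alpha'$. It defines a locally constant function on $(M')^\circ|_{C_\theta}$, which extends to a locally constant function $c_\theta$ on $M'|_{C_\theta}$.

Every value of $c_\theta$ contains an element of degree one, hence an element different from $1$. For each coset $c$ which occurs, choose a first letter $\nu(c)\in V$ of one of its nontrivial elements.

Let $(\chi_\theta)$ be a partition of unity on $B$ subordinate to the sets $C_\theta^*$. For $t\in M'$ lying over $z$, put
$$\rho_0(t)=\sum_\theta\chi_\theta(z)\,\nu(c_\theta(t))\in\mathbf R^N .$$
This is continuous in $t$.

We claim that the vertices occurring in the sum are pairwise close. Let $I$ be the set of $\theta$ with $z\in C_\theta^*$. Moving $t$ slightly, we may assume $z\in B^\circ$. By 4.2.3(a), a single path $\alpha'$ can be used for all $\theta\in I$. So the cosets $c_\theta(t)$ have a common element $w$, and they all lie in $wW(\bigcup_{\theta\in I}V_\theta)$. The claim now follows from 4.2.3(c) and 4.1.1.

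Thus $\rho_0(t)$ lies within $10\delta$ of $K$, and we may define
$$\rho=r_0\circ\rho_0:M'\to K .$$

**4.4.2. The map from $K$.** Let $P$ be the set of real points of $\Omega$ at which all $\ell_a\geq0$. It is convex. The subset $P^\circ$ is the one on which all $\ell_a>0$; it is convex and contains $[o,z)$ for every $z\in P$.

Define $b:K\to P$ by sending the barycenter of $\tau$ to $b_\tau$, and extending linearly over the barycentric subdivision. Let $K_v$ be the closed star of $v$ in that subdivision. The $K_v$ cover $K$. Two distinct ones meet only if their indices are the endpoints of an edge $a$, and by 3.1.2(2),
$$b(K_{a^-}\cap K_{a^+})\subset D_a .$$

Let $z\in P\cap D_a$, let $\Delta$ be an adapted ball with center $z$, and take $z'\in[o,z)\cap\Delta$. Let $m$ be the loop which follows $[o,z']$, goes around a meridian of $D_a$ in $\Delta^\circ$, and returns along the segment. This loop lies in one of the $C_\theta$, so
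$$\lambda(m)=[a^+]-[a^-],\qquad\varphi(m)=s_{a^-}^{-1}s_{a^+}.\tag{$**$}$$
Multiplying such loops or their inverses along an edge path from $v_0$ to $v$, we find $g_v\in\Pi$ with
$$\lambda(g_v)=[v]-[v_0],\qquad\varphi(g_v)=s_{v_0}^{-1}s_v .$$

Let $j_v:P^\circ\to M'$ be the lift of the inclusion which sends $o$ to the point represented by $g_v$. It extends continuously to $P$. Indeed, for any adapted ball $\Delta$ with center $z\in P$, the convex set $P^\circ\cap\Delta$ is mapped into one component of $M'|_\Delta$, and that component has just one point over $z$.

We claim that $j_{a^-}=j_{a^+}$ on $P\cap D_a$. With $z,z',m$ as above, $(**)$ shows that $g_{a^-}m$ and $g_{a^+}$ have the same images under $\lambda$ and $\varphi$. So $j_{a^+}(z')$ is obtained from $j_{a^-}(z')$ by following a loop in $\Delta^\circ$. The two points lie in the same component of $M'|_\Delta$, which gives $j_{a^-}(z)=j_{a^+}(z)$.

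The maps $j_v\circ b|_{K_v}$ therefore fit together into a map $\sigma:K\to M'$ lying over $b$.

**Proposition 4.4.3.** *The composition $\rho\circ\sigma$ is homotopic to the identity of $K$.*

*Proof:* Let $x\in K_v$, and suppose $z=b(x)\in C_\theta$. We compute $c_\theta(\sigma(x))$ at a nearby point $j_v(z')$, with $z'\in P^\circ\cap C_\theta$. We may take $\alpha'=[o,z']$ and $\alpha=g_v\alpha'$. This gives
$$c_\theta(\sigma(x))=s_{v_0}\,\varphi(g_v)\,W_\theta=s_vW_\theta .$$
Since $v$ is a first letter of $s_v$, Lemma 4.1.1 shows that $\nu(s_vW_\theta)$ is close to $v$. Hence
$$|\rho_0\sigma(x)-x|\leq10\delta+\mu\leq11\delta .$$
The straight-line homotopy from $x$ to $\rho_0\sigma(x)$ stays in the domain of $r_0$. Composing it with $r_0$ proves the proposition. ///

## 5. Projective varieties

### 5.1 Roots of line bundles

To form a global version of $\widehat B$ we need $p$-th roots of the bundles $\mathcal O(\bar D_a)$. We take them in a way which does not disturb $\Omega$.

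**Lemma 5.1.1.** *There is a connected smooth projective variety $Y_0$ with a surjective morphism $\pi:Y_0\to Y$ such that:*

1. *the divisors $\pi^*\bar D_a$ are smooth and cross normally;*
2. *$\pi^*\mathcal O(\bar D_a)\cong L_a^{\otimes p}$ for some line bundles $L_a$;*
3. *the map $\Omega\to Y$ lifts to a continuous map $\Omega\to Y_0$.*

*Proof:* Choose a line bundle $\mathcal A$ on $Y$ such that each $N_a=\mathcal O(\bar D_a)\otimes\mathcal A^{\otimes p}$ is generated by sections $u_{a,1},\dots,u_{a,m}$. Put $Y^+=Y\times(\mathbf P^m)^E$. Let $\psi_a:Y^+\to\mathbf P^{k_a}$ be the morphism given by the complete linear system of $N_a\boxtimes\mathcal O_a(p)$, where $\mathcal O_a(1)$ comes from the $a$-th factor.

Trivialize each $N_a$ continuously over $\Omega$. Lift $\Omega$ to $Y^+$ by using the point $[1:\overline{u_{a,1}}:\dots:\overline{u_{a,m}}]$ in the $a$-th factor. Along this lift the section $x_0^{p-1}\sum_ju_{a,j}x_j$ has the nonzero value $\sum_j|u_{a,j}|^2$. So the compact set $\psi_a(\Omega)$ misses one hyperplane of $\mathbf P^{k_a}$, and hence misses all nearby ones.

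There is thus a nonempty open set, in the usual topology, of coordinate systems on the $\mathbf P^{k_a}$ in which each $\psi_a(\Omega)$ misses all coordinate hyperplanes. Take a general such system. Pull back to $Y^+$ the endomorphism of $\prod_a\mathbf P^{k_a}$ which raises every coordinate to the $p$-th power.

By Kleiman's transversality theorem [Kl], the resulting finite cover of $Y^+$ is smooth. So are the inverse images of all intersections of the $\bar D_a$, and they have the expected codimensions. This gives (1).

On the cover, $N_a\boxtimes\mathcal O_a(p)$ becomes a $p$-th power, which gives (2). The cover is unramified along the lift of the contractible set $\Omega$, so $\Omega$ lifts further. Let $Y_0$ be the component containing this lift. ///

### 5.2 The global quotient

Let $u_a$ be the section of $L_a^{\otimes p}$ defining $\pi^*\bar D_a$. Put
$$Y_1=\{(y,(t_a)):\ y\in Y_0,\ \ t_a\in L_{a,y},\ \ t_a^p=u_a(y)\},\qquad Z=Y_1/A .$$
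The variety $Y_1$ is projective, and it is smooth by 5.1.1(1). It is connected, because the inertia groups along the nonempty divisors $\pi^*\bar D_a$ generate $(\mathbf Z/p)^E$.

**Proposition 5.2.1.** *The complex $K$ is a homotopy retract of a connected covering space of $Z$.*

*Proof:* On $Y_0\times_YB$, the quotient $u_a/f_a$ is a nowhere vanishing section of $L_a^{\otimes p}$. Let $Y_0'$ be the space of points of $Y_0\times_YB$ together with $p$-th roots $\epsilon_a\in L_a$ of all these sections. It is a covering space of $Y_0$, possibly disconnected, and it maps to $B$.

The substitution $t_a=y_a\epsilon_a$ gives an equivariant identification $Y_1\times_{Y_0}Y_0'=\widehat B\times_BY_0'$. Dividing by $A$, we get
$$Z\times_{Y_0}Y_0'=M\times_BY_0' .$$
By 4.3.2, the space $Z^+=M'\times_BY_0'$ is therefore a covering space of $Z$.

By 5.1.1(3) and the contractibility of $\Omega$, the map $Y_0'\to B$ has a section $i$ over $\Omega$. The composition
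$$K\xrightarrow{\ (\sigma,\ i\circ b)\ }Z^+\longrightarrow M'\xrightarrow{\ \rho\ }K$$
equals $\rho\circ\sigma$, which is homotopic to the identity by 4.4.3. Take the component of $Z^+$ containing the image of $K$. ///

### 5.3 Removing the singularities

It is here that the prime $p$ has to be inverted.

**Proposition 5.3.1.** *Let a finite $p$-group $A$ act on a connected smooth projective variety $Y_1$, and put $Z=Y_1/A$. Let $d\geq2$. There is a connected smooth projective variety $X$ of dimension $d$, with a morphism $X\to Z$, such that:*

1. *$\pi_1(X)\to\pi_1(Z)$ is an isomorphism;*
2. *every map to $Z[1/p]$ which comes from a map $J\to Z$, with $J$ a CW complex of dimension at most $d$, lifts up to homotopy to $X[1/p]$.*

*Proof:* Let $U$ be the sum of $m=d+2$ copies of the regular representation of $A$. The open set $U^{\rm free}$ on which $A$ acts freely is the complement of finitely many subspaces of codimension at least $m$. It is therefore $(2m-2)$-connected.

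Let $X_1$ be a projective resolution of
$$Z_1=(Y_1\times\mathbf P(U\oplus\mathbf C))/A$$
which is an isomorphism over the smooth locus. It maps to $Z$, and it contains $X_0=(Y_1\times U^{\rm free})/A$ as an open subset.

Resolving quotient singularities does not change the fundamental group ([Ko], Theorem 7.8), so $\pi_1(X_1)=\pi_1(Z_1)$. Let $\tilde A$ be the group of all lifts of elements of $A$ to the universal covering of $Y_1$. By Armstrong's theorem [Ar], $\pi_1(Z)$ is the quotient of $\tilde A$ by the subgroup generated by the elements having a fixed point. The same description holds for $\pi_1(Z_1)$, because $A$ fixes a point of $\mathbf P(U\oplus\mathbf C)$. Thus $\pi_1(X_1)=\pi_1(Z)$. Call this group $G$.

Let $\mathcal M$ be any local system of $\mathbf Z[1/p]$-modules on $Z$. Since $|A|$ is invertible in the coefficients, for $k\leq2m-2$ we have
$$H^k(Z,\mathcal M)=H^k(Y_1,\mathcal M)^A=H^k(Y_1\times U^{\rm free},\mathcal M)^A=H^k(X_0,\mathcal M).$$
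Replace $X_0\to Z$ by an inclusion of CW complexes. Then
$$H^k(Z,X_0;\mathcal M)=0\qquad\text{for }k\leq d+2 .$$

Both $X_1[1/p]$ and $Z[1/p]$ fiber over $K(G,1)$. The fibers are simply connected and their homotopy groups are $\mathbf Z[1/p]$-modules. By obstruction theory over $K(G,1)$, the map $X_0\to X_1[1/p]$ extends to the $(d+1)$-skeleton of $Z$, since the obstructions lie in the groups just shown to vanish. For the same reason, the composition of this extension with $X_1[1/p]\to Z[1/p]$ is homotopic to the localization map on the $d$-skeleton. Cellular approximation now gives (2) for $X_1$.

Finally, let $X\subset X_1$ be a smooth complete intersection of very ample divisors, of dimension $d$. By the Lefschetz theorem the inclusion is $d$-connected, and it remains so after localization. Hence $X$ inherits (1) and (2). ///

## 6. Universality results

### 6.1 The main theorems

**Theorem 6.1.1.** *Let $K$ be a finite connected CW complex and $p$ a prime. There is a smooth projective variety $Y_1$ with an action of an elementary abelian $p$-group $A$, such that $K$ is a homotopy retract of a connected covering space of $Y_1/A$.*

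*Proof:* Replace $K$ by a homotopy equivalent finite simplicial complex of positive dimension, and apply 5.2.1. ///

**Theorem 6.1.2.** *Let $K$ be a finite connected CW complex of dimension at most $d$, where $d\geq2$, and let $p$ be a prime. There is a smooth projective variety $X$ of dimension $d$, and a connected covering space $X'\to X$ with $\pi_1(X')\cong\pi_1(K)$, such that $K[1/p]$ is a homotopy retract of $X'[1/p]$.*

*Proof:* Let $K\to Z'\to K$ be the maps given by 6.1.1, where $Z'$ is a covering of $Z=Y_1/A$. Replacing $Z'$ by its covering which belongs to the image of $\pi_1(K)$, we may assume $\pi_1(Z')=\pi_1(K)$.

Take $X\to Z$ as in 5.3.1, and put $X'=X\times_ZZ'$. This covering is connected and has the same fundamental group as $Z'$.

The map $K\to Z[1/p]$ lifts up to homotopy to $X[1/p]$. Homotopies lift to coverings, so $K\to Z'[1/p]$ lifts up to homotopy to a map $j:K\to X'[1/p]$. Apply §2.2 to $j$ and the composition $X'\to Z'\to K$. ///

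On fundamental groups, the case $d=2$ says that every finitely presented group is a subgroup of the fundamental group of a smooth projective surface. At the other extreme, if $K$ is simply connected then $X'=\tilde X$.

**Corollary 6.1.3.** *Let $K$ be a simply connected finite complex of dimension at most $d$, where $d\geq2$. There is a smooth projective variety $X$ of dimension $d$ such that, for every prime $\ell$, the localization $K_{(\ell)}$ is a homotopy retract of $\tilde X_{(\ell)}$. In particular $K_{\mathbf Q}$ is a homotopy retract of $\tilde X_{\mathbf Q}$.*

*Proof:* Let $X_2$ and $X_3$ be given by 6.1.2 for $p=2$ and $p=3$. Let $X\subset X_2\times X_3$ be a smooth complete intersection of very ample divisors, of dimension $d$.

For each of the two values of $p$, the map $K\to\tilde X_p[1/p]$ gives a map to the localized product. By the Lefschetz theorem this map factors through $\tilde X[1/p]$. The retraction is the composition $\tilde X\to\tilde X_p\to K$. Now localize further, using a value $p\neq\ell$. ///

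### 6.2 One variety for all complexes

Recall that a group has type $F_d$ if it has a classifying space with finite $d$-skeleton. In this subsection only, we use the following theorem of Bartholdi and Mikhailov [BM]; the stronger version for $F_\infty$ is in [OA].

*For every $d\geq2$, every finitely presented group embeds in a group of type $F_d$.*

Combine this with Higman's theorem [Hi](ii) and the usual effective embedding of a countable group in a finitely generated one. It follows that every countable recursively presented group embeds in a group of type $F_d$, by a map which is computable on generators.

**Proposition 6.2.1.** *For each $d\geq2$ there is a finite connected complex $U_d$ of dimension at most $d$, with a connected covering space of which every finite connected complex of dimension at most $d$ is a homotopy retract.*

*Proof:* Consider complexes built from simplices whose vertices carry distinct colors from $\{0,\dots,d\}$. Every finite connected complex of dimension at most $d$ is homotopy equivalent to a finite simplicial complex of this kind which is a union of $d$-simplices. To see this, subdivide barycentrically and enlarge each maximal simplex of lower dimension.

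List all these complexes effectively. Let $S_0$ be their wedge, formed at vertices of color $0$, and let $\tau_0,\tau_1,\dots$ be its $d$-simplices.

Let $G$ be the free group on $t_1,t_2,\dots$, and put $t_0=1$. Form $S$ from $G\times S_0$ by identifying $(g,\tau_i)$ with $(gt_i,\tau_0)$, respecting colors. This is a tree of copies of $S_0$, glued along closed simplices. A complex retracts onto any of its closed simplices, so $S$ retracts onto $S_0$.

The group $G$ acts on $S$, preserving colors, with quotient a single $d$-simplex. The stabilizer $G_\tau$ of a face $\tau$ of $\tau_0$ is generated by the $t_j^{-1}t_i$ for which $\tau_i$ and $\tau_j$ share their face with the colors of $\tau$. In particular $G$ is recursively presented, and each $G_\tau$ has a recursively enumerable set of generators.

We now enlarge one stabilizer, keeping these properties. Given $\tau$, embed $G$ computably in a group $\Lambda$ of type $F_d$, and put
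$$G'=G*_{G_\tau}\Lambda .$$
Form $S'$ from $G'\times_GS$ by identifying $(gx,\tau)$ with $(g,\tau)$ for all $g\in G'$ and $x\in\Lambda$. This is a union of copies of $S$, glued along closed simplices in the pattern of the Bass–Serre tree. Again it retracts onto $S$, and its quotient by $G'$ is a single simplex.

The stabilizer of $\tau$ is now $\Lambda$. The stabilizer of a face of $\tau$ is generated by its old stabilizer and $\Lambda$. The stabilizers of the other faces of $\tau_0$ are unchanged. The group $G'$ is recursively presented, and the stabilizers still have recursively enumerable sets of generators.

Apply this operation once to each face of $\tau_0$, in order of decreasing dimension. No step changes a stabilizer which was treated earlier. We end with a group $G$ acting on a connected complex $S$ which retracts onto $S_0$, with finitely many orbits of simplices and with all stabilizers of type $F_d$.

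The Borel construction $S\times_GEG$ is assembled from the finitely many spaces $\tau\times K(G_\tau,1)$. It therefore has a model with finite $d$-skeleton ([Ge], §6.1). Let $U_d$ be this skeleton. It has a connected covering which is the $d$-skeleton of a complex homotopy equivalent to $S$. Each complex in our list is a retract of $S$, and its inclusion factors up to homotopy through that skeleton. ///

**Theorem 6.2.2.** *Fix $d\geq2$ and a prime $p$. There are a smooth projective variety $X$ of dimension $d$ and a connected covering space $X''\to X$ such that $K[1/p]$ is a homotopy retract of $X''[1/p]$ for* every *finite connected complex $K$ of dimension at most $d$.*

*In particular, $\tilde X_{\mathbf Q}$ has as retracts the rationalizations of all simply connected finite complexes of dimension at most $d$.*

*Proof:* Apply 6.1.2 to $U_d$, and pull back to $X'$ the covering given by 6.2.1. For the last statement, pass to universal coverings. ///

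The same argument with 6.1.1 gives a single projective variety with quotient singularities for which the conclusion holds integrally.

### 6.3 Consequences for Hodge theory and nonabelian cohomology

**6.3.1.** A nontrivial Massey product in a retract remains nontrivial in the ambient space. So every nontrivial rational Massey product of a simply connected finite complex occurs in the universal covering of a smooth projective variety. For example,
$$K=(S^2\vee S^2)\cup_{[\iota_1,[\iota_1,\iota_2]]}e^5$$
gives a smooth projective $5$-fold whose universal covering is not formal.

Weights fail too. There are simply connected finite complexes, not rationally contractible, whose rationalizations have only finitely many homotopy classes of self-maps [AL]. Such a complex cannot be a rational retract of a simply connected smooth variety, projective or not. Indeed, Morgan's weight decomposition [Mo] would provide self-maps whose action on reduced cohomology depends polynomially on a parameter, and passes from zero to the identity. By 6.1.3, the complex is nevertheless a rational retract of the universal covering of a smooth projective variety.

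We come now to question (C). Let $i\geq2$. Call a class in $\pi_i(X)\otimes\mathbf Q$ *invisible* if it is killed by every $\pi_1(X)$-equivariant homomorphism to a linear representation on a finitely generated projective module over a commutative $\mathbf Q$-algebra.

Let $T$ be a coefficient stack as in the introduction. A point of $\underline{Hom}(X_B,T)$ with values in a commutative $\mathbf C$-algebra $R$ is a map $X\to T(\operatorname{Spec}R)$. The higher homotopy groups of the target are finitely generated projective $R$-modules, on which its fundamental group acts linearly. Thus invisible classes are killed by all nonabelian cohomology classes, including those which vary in families.

**Theorem 6.3.2.** *Let $K$ be a simply connected finite complex. There is a smooth projective variety $X$, and a map $K_{\mathbf Q}\to\tilde X_{\mathbf Q}$ admitting a homotopy retraction, such that the image of $\pi_i(K)\otimes\mathbf Q$ consists of invisible classes for every $i\geq2$.*

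*Proof:* Higman's group [Hi](i) is finitely presented and has no nontrivial finite quotient. It has generators $x_1,\dots,x_4$, of which $x_1$ and $x_3$ generate a free group of rank two ([Se](ii), I.1.4). Let $J_0$ be its presentation complex.

Let $i_1,i_2,i_3:K\to K\times K$ be the two inclusions and the diagonal. Each has a based retraction. Form $J$ by attaching two cylinders $K\times[0,1]$ to $(K\times K)\vee J_0$. The ends of the first are attached by $i_1$ and $i_3$, with the basepoint running along $x_1$. The ends of the second are attached by $i_2$ and $i_3$, with the basepoint running along $x_3$. Then $\pi_1(J)$ is Higman's group.

The universal covering $\tilde J$ consists of $\tilde J_0$, a copy of $K\times K$ at each vertex, and a cylinder along each edge labelled $x_1$ or $x_3$. These edges form a forest.

We define a map $\tilde J\to K$. Send $\tilde J_0$ to the basepoint, and use the first projection on one copy of $K\times K$. Extend outward along the tree containing that copy, using the retractions of $i_1,i_2,i_3$ to cross each cylinder. Use the constant map on the other trees. This exhibits $i_1:K\to\tilde J$ as a retract.

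Apply 6.1.2 to $J$. We obtain $X$, with $K_{\mathbf Q}$ a retract of $\tilde X_{\mathbf Q}$, and with a map $\pi_i(J)\to\pi_i(X)\otimes\mathbf Q$ which is equivariant for Higman's group.

A finitely generated linear group over a commutative ring is residually finite, so Higman's group acts trivially on each of the representations in question. Let $\alpha\in\pi_i(K)$. Because of the cylinders, $i_1\alpha$, $i_2\alpha$ and $i_3\alpha$ have the same image in any such representation. But $i_3\alpha=i_1\alpha+i_2\alpha$, so this image is zero. ///

### 6.4 Problems

**6.4.1. Problem:** Is every finite connected complex, without localization, a homotopy retract of a covering space of a smooth projective variety?

Theorem 6.1.1 gives this for quotient singularities, and Corollary 6.1.3 gives it at each prime in the simply connected case. We do not know how to combine the retractions belonging to different primes.

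**6.4.2. Problem:** Which simply connected finite complexes are rational retracts of $\tilde X$ when $\pi_1(X)$ is required to be abelian, or linear?

The results above show that a restriction on such retracts can hold only under some hypothesis on the fundamental group. The abelian case, considered in [Si](i), is the natural place to look for one.

## References

[AL] M. Arkowitz, G. Lupton. Rational obstruction theory and rational homotopy sets. *Math. Z.* **235** (2000), 525–539.

[Ar] M. A. Armstrong. The fundamental group of the orbit space of a discontinuous group. *Proc. Cambridge Philos. Soc.* **64** (1968), 299–301.

[BC] M. Baker, D. Cooper. A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds. *J. Topol.* **1** (2008), 603–642.

[BM] L. Bartholdi, R. Mikhailov. Every countable group embeds in a group of type $\mathrm{FP}_n$. Preprint, arXiv:2609.37562.

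[BDH] G. Baumslag, E. Dyer, A. Heller. The topology of discrete groups. *J. Pure Appl. Algebra* **16** (1980), 1–47.

[BHW] N. Bergeron, F. Haglund, D. Wise. Hyperplane sections in arithmetic hyperbolic manifolds. *J. London Math. Soc.* **83** (2011), 431–448.

[BB] M. Bestvina, N. Brady. Morse theory and finiteness properties of groups. *Invent. Math.* **129** (1997), 445–470.

[BG] S. Bloch, D. Gieseker. The positivity of the Chern classes of an ample vector bundle. *Invent. Math.* **12** (1971), 112–117.

[BHC] A. Borel, Harish-Chandra. Arithmetic subgroups of algebraic groups. *Ann. of Math.* **75** (1962), 485–535.

[BK] A. Bousfield, D. Kan. *Homotopy limits, completions and localizations.* Lecture Notes in Math. **304**, Springer (1972).

[BH] M. Bridson, A. Haefliger. *Metric spaces of non-positive curvature.* Springer (1999).

[CDP] M. Coornaert, T. Delzant, A. Papadopoulos. *Géométrie et théorie des groupes.* Lecture Notes in Math. **1441**, Springer (1990).

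[DGMS] P. Deligne, P. Griffiths, J. Morgan, D. Sullivan. Real homotopy theory of Kähler manifolds. *Invent. Math.* **29** (1975), 245–274.

[DPS] A. Dimca, S. Papadima, A. Suciu. Non-finiteness properties of fundamental groups of smooth projective varieties. *J. reine angew. Math.* **629** (2009), 89–105.

[Ge] R. Geoghegan. *Topological methods in group theory.* Graduate Texts in Math. **243**, Springer (2008).

[Gr] E. Green. *Graph products of groups.* Thesis, University of Leeds (1990).

[Hi] G. Higman.
(i) A finitely generated infinite simple group. *J. London Math. Soc.* **26** (1951), 61–64.
(ii) Subgroups of finitely presented groups. *Proc. Roy. Soc. London Ser. A* **262** (1961), 455–475.

[HW] W. Hu, P. Wu. Projective surfaces with infinite fundamental group and trivial profinite completion. Preprint, arXiv:2611.17847.

[KK] M. Kapovich, J. Kollár. Fundamental groups of links of isolated singularities. *J. Amer. Math. Soc.* **27** (2014), 929–952.

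[KPT] L. Katzarkov, T. Pantev, B. Toën. Schematic homotopy types and non-abelian Hodge theory. *Compos. Math.* **144** (2008), 582–632.

[Kl] S. Kleiman. The transversality of a general translate. *Compositio Math.* **28** (1974), 287–297.

[Ko] J. Kollár. Shafarevich maps and plurigenera of algebraic varieties. *Invent. Math.* **113** (1993), 177–215.

[LN] I. Leary, B. Nucinkis. Every CW-complex is a classifying space for proper bundles. *Topology* **40** (2001), 539–550.

[Mo] J. Morgan. The algebraic topology of smooth algebraic varieties. *Publ. Math. I.H.E.S.* **48** (1978), 137–204.

[MS] G. D. Mostow, Y.-T. Siu. A compact Kähler surface of negative curvature not covered by the ball. *Ann. of Math.* **112** (1980), 321–360.

[OA] OpenAI. A universal group of type $F_\infty$. Preprint (September 2026), github.com/openai/math.

[Pr] J. P. Pridham.
(i) Pro-algebraic homotopy types. *Proc. London Math. Soc.* **97** (2008), 273–338.
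(ii) Real non-abelian mixed Hodge structures for quasi-projective varieties: formality and splitting. arXiv:1104.1409.

[Se] J.-P. Serre.
(i) Sur la topologie des variétés algébriques en caractéristique $p$. *Symposium internacional de topología algebraica*, Mexico (1958), 24–53.
(ii) *Trees.* Springer (1980).

[Si] C. Simpson.
(i) Algebraic aspects of higher nonabelian Hodge theory. arXiv:math/9902067.
(ii) Local systems on proper algebraic V-manifolds. *Pure Appl. Math. Q.* **7** (2011), 1675–1759.

[ST] M. Stover, D. Toledo. Residual finiteness for central extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties. arXiv:2108.12404.

[Toe] B. Toën. Champs affines. *Selecta Math.* **12** (2006), 39–135.

[Tol] D. Toledo. Projective varieties with non-residually finite fundamental group. *Publ. Math. I.H.E.S.* **77** (1993), 103–119.
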